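\documentclass[10pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\def\immerses{\looparrowright}
\def\RR{\mathbb{R}}
\def\QQ{\mathbb{Q}}
\def\zee{\mathbb{Z}}
\def\ess{\mathbb{S}}
\def\WW{\mathbb{W}}
\def\BB{\mathcal{B}}
\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Summits and $W$-cycles for several words}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We extend the $W$-cycles theorem from one loop to an arbitrary
  finite family of loops, with the same optimal constant.  Pull back a
  family of distinct primitive loops along an immersion of finite
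  graphs $\Gamma'\immerses\Gamma$.  If the resulting circles jointly
  cover every edge of $\Gamma'$ at least twice, then their degree over
  one of the loops is at most $-\chi(\Gamma')$.  The Louder--Wilton
  dependence inequality extends in the same way.  It follows that
  integral chains in free groups have the sharp gap $1/2$ in stable
  commutator length.
\end{abstract}

\section{Introduction}

Wise's $W$-cycles conjecture \cite{wise} concerns the closed lifts of
a single loop along an immersion of graphs.  In this note we count the
lifts of several loops at once.

Let $\Gamma$ be a finite graph, and let $\WW=W_1\sqcup\dots\sqcup W_k$
be a non-empty union of circles.  Call an immersion
$\Lambda:\WW\immerses\Gamma$ \emph{primitive} if none of the $k$
cyclic words in the edges of $\Gamma$ that it spells is a proper
power, and no two of them are equal or inverse to each other.  Let
$\Gamma'\immerses\Gamma$ be an immersion of a finite core graph, not
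necessarily connected, and let $\ess$ be a non-empty union of circular
components of the fibre product $\Gamma'\times_\Gamma\WW$.  The two
projections
\[
\Lambda':\ess\immerses\Gamma'\qquad\text{and}\qquad\sigma:\ess\to\WW
\]
are an immersion and a covering map, respectively, and we write
$\deg_i\sigma\geq 0$ for the degree of $\sigma$ over $W_i$.  The map
$\Lambda'$ is \emph{irreducible} if it passes at least twice over
every edge of $\Gamma'$.

Wise's conjecture was settled by Louder and Wilton and, independently,
by Helfer and Wise \cite{helferwise}.  It is a consequence of the next
statement.

\begin{theorem}[{\cite[Theorem~2]{stackings}}]
  \label{thm:oneword}
  If $k=1$, $\Lambda$ is primitive and $\Lambda'$ is irreducible, then
  $\deg\sigma\leq-\chi(\Gamma')$.
\end{theorem}

For one loop, this has since been refined in several ways.  Let
$\hat\Gamma$ be the pushout of $\Lambda'$ and $\sigma$, that is, the
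graph obtained from $\Gamma'\sqcup\WW$ by identifying $\Lambda'(s)$
with $\sigma(s)$ for all $s\in\ess$.  The dependence theorem of Louder
and Wilton \cite{negative} improves the bound to
$\chi(\hat\Gamma)-\chi(\Gamma')+1$.  There is also an analogue for
modules over free group algebras \cite{shomroni}, and a better
constant for generic words \cite{tashma}.

Less is known for several loops.  The proof of
Theorem~\ref{thm:oneword} applies whenever $\Lambda$ has a good
stacking, as the relators of a staggered presentation do, and
\cite{tashma} treats generic families.  But a family as simple as
$a,b,ab$ has no good stacking.  Nor can one treat the loops one at a
time, since $\Lambda'$ may be irreducible even though the lifts of
each individual loop are embedded.  We show that no hypothesis on the
family is needed beyond primitivity.

\begin{theorem}
  \label{maintheorem}
  Let $\Lambda:\WW\immerses\Gamma$ be any primitive immersion.
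  \begin{enumerate}
  \item There is an index $i$, depending only on $\Lambda$, such that
    \[
    \deg_i\sigma\leq-\chi(\Gamma')
    \]
    for all $\Gamma'$ and $\ess$ for which $\Lambda'$ is irreducible.
  \item If $\Lambda'$ is irreducible and $\sigma$ is surjective, then
    \[
    \min_i\deg_i\sigma\;\leq\;\chi(\hat\Gamma)-\chi(\Gamma')+1
    \;\leq\;-\chi(\Gamma').
    \]
  \end{enumerate}
\end{theorem}

Surjectivity of $\sigma$ can always be arranged by discarding
components of $\WW$.  When $k=1$ we recover Theorem~\ref{thm:oneword}
and the dependence inequality, neither of which is used in the proof.

The theorem is sharp.  If $\Gamma$ is a rose with two petals,
$\Lambda$ passes at least twice over each petal, and $\Gamma'$ is a
$d$-sheeted cover, then the full pullback has
$\deg_i\sigma=d=-\chi(\Gamma')$ for every $i$.  It can also happen
that only one index satisfies the bound, and that this is not the
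index of the longest loop.  Indeed, the identity
$(abaab)^2=(aba)^2\,baab$ shows that the rose with petals labelled
$(aba)^2$ and $baab$ is covered twice by lifts of $abaab$, $aba$ and
$baab$, of degrees $2$, $2$ and $1$.

Our first application is to stable commutator length, for which we
refer to \cite{sclbook}.  Duncan and Howie \cite{duncanhowie} proved
that $\scl(w)\geq 1/2$ for each non-trivial element $w$ of a free
group.  For integral chains, the best previous gap known to us is
Tao's $1/8$ \cite{tao}.  Modulo conjugacy and homogeneity, every
non-zero integral chain has the form considered below, so the true gap
is $1/2$.  It is attained by $[a,b]$.

\begin{corollary}
  \label{cor:scl}
  Let $w_1,\dots,w_k$ generate pairwise non-conjugate maximal cyclic
  subgroups of a free group $F$, and let $c=\sum n_iw_i$ be a
  null-homologous chain with non-zero integer coefficients.  Then
  \[
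  \scl(c)\geq\tfrac12\min_i|n_i|.
  \]
\end{corollary}

\begin{proof}
  We may take $F$ to be the fundamental group of a finite rose
  $\Gamma$, and represent the $w_i$ by a primitive immersion
  $\Lambda$.  Calegari proved that $c$ has an extremal surface, and
  that extremal surfaces are $\pi_1$-injective
  \cite{sclbook,rational}.  After discarding components that
  contribute nothing, we obtain an integer $N\geq1$ and a map to
  $\Gamma$ from a compact oriented surface $\Sigma$ with
  $-\chi(\Sigma)=2N\scl(c)$, such that $\partial\Sigma$ has total
  signed degree $Nn_i$ over $w_i$, and each component of $\Sigma$ is
  $\pi_1$-injective and has negative Euler characteristic.

  Represent the components of $\Sigma$ by immersed core graphs.  The
  boundary curves of a component generate pairwise non-conjugate
  maximal cyclic subgroups of its fundamental group, so they are
  represented by distinct circles in the fibre product with $\WW$.
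  Let $\ess$ be the union of these circles, and let $\Gamma'$ be its
  image in the union of the core graphs.  Since $\partial\Sigma$ is
  null-homologous in $\Sigma$, each edge of $\Gamma'$ is traversed an
  even number of times.  Hence $\Lambda'$ is irreducible, and
  \[
  N\min_i|n_i|\leq\min_i\deg_i\sigma\leq-\chi(\Gamma')\leq-\chi(\Sigma).
  \qedhere
  \]
\end{proof}

For instance, suppose that $x_1,\dots,x_k\in F$ are non-trivial and
that no two of them have conjugate non-trivial powers.  If
$x_1^{n_1}\cdots x_k^{n_k}$ is a product of $g$ commutators, with all
$n_i\geq1$, then $\min_i n_i\leq 2g+k-2$.  The case $g=0$, $k=3$ is
due to Lyndon and Sch\"utzenberger \cite{lyndon}.

Linton \cite{linton} showed that, for a subgroup $H<F$ of rank $r$, at
most $r$ conjugacy classes of maximal cyclic subgroups $M<F$ have a
representative with $12r\leq[M:H\cap M]<\infty$.  We can lower $12r$
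to $r$, and say how the exceptions sit in $H$.

\begin{corollary}
  \label{cor:powers}
  Let $H<F$ have finite rank $r\geq1$.  The maximal cyclic subgroups
  of $H$ that have index at least $r$ in a cyclic subgroup of $F$ fall
  into at most $r$ conjugacy classes in $H$.  These classes have
  representatives whose generators form part of a basis of $H$.
\end{corollary}

\begin{proof}
  Represent finitely many of the classes by immersed circles in the
  core graph $\Gamma'$ of $H$.  Each covers a primitive loop with
  degree at least $r$, while their image has Euler characteristic at
  least $1-r$.  By Theorem~\ref{maintheorem}, applied to this image,
  some edge $e$ is traversed exactly once, say by the circle $\gamma$.
  Then $H=\pi_1(\Gamma'\smallsetminus e)*\langle\gamma\rangle$, and
  the other circles lie in $\Gamma'\smallsetminus e$.  Repeating the
  argument there shows that the circles are represented by part of a
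  basis.  In particular, there are at most $r$ of them.
\end{proof}

The threshold $r$ is optimal for $r\geq2$.  The kernel of the map
$\langle a,b\rangle\to\zee/(r-1)$ sending $a$ to $1$ and $b$ to $0$
has rank $r$, and meets each of the subgroups $\langle ab^j\rangle$ in
index $r-1$.  The pushout in Theorem~\ref{maintheorem} also controls
the loss of rank when roots are adjoined.

\begin{corollary}
  \label{cor:roots}
  Let $H<F$ be finitely generated and non-cyclic, and let
  $u_1,\dots,u_m$ generate pairwise non-conjugate maximal cyclic
  subgroups of $H$, relative to which $H$ is freely indecomposable.
  If $u_j=v_j^{n_j}$ with $v_j\in F$ and $n_j\geq n$ for all $j$, then
  \[
  \rk\langle H,v_1,\dots,v_m\rangle\leq\rk H-n+1.
  \]
\end{corollary}

\begin{proof}
  We may assume that $H$ and the $v_j$ generate $F=\pi_1\Gamma$.  Let
  $\Gamma'$ be the core graph of $H$ and let $\ess$ represent the
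  $u_j$.  An edge traversed at most once would give a relative free
  splitting, so $\Lambda'$ is irreducible.  The pushout $\hat\Gamma$
  is connected, and the image of its fundamental group in $F$ contains
  $H$ and all roots of the $u_j$.  Therefore
  $\rk F\leq1-\chi(\hat\Gamma)\leq 2-\chi(\Gamma')-n$.
\end{proof}

For $m=1$ this is contained in \cite{negative}; for $n=2$, compare
\cite{louder}.

The proof of Theorem~\ref{maintheorem} replaces a good stacking by the
\emph{summit} of a finite set of axes in the Cayley tree.  The
principle that the greatest cell on a line, in an invariant order,
contributes to the Euler characteristic comes from Mineyev's proof of
the Hanna Neumann conjecture and Dicks' account of it
\cite{mineyev,dicks}.  Our bookkeeping is modelled on the filtration
arguments of \cite{negative}, and on the use of invariant polymatroids
in \cite{shomroni}.  The main new step is Lemma~\ref{lem:extreme}, an
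analogue for axes of Bowditch's diffuseness \cite{bowditch}.  It takes
the place of the tower argument of \cite{stackings}, and is proved by
deforming an action on the real line.  Actions on the line were also
used to build stackings by Chen and Lodha \cite{chenlodha}.

\section{Summits}

Identifying all the vertices of $\Gamma$ affects neither the
hypotheses nor the conclusions of Theorem~\ref{maintheorem}, so from
now on $\Gamma$ is a rose.  Let $F=\pi_1\Gamma$, and let $T$ be the
Cayley tree.  Its vertex set is $F$, it has an edge from $u$ to $ux$
for each generator $x$, and $F$ acts on it by left multiplication.  An
\emph{axis} is the invariant line of a non-trivial element.  Its
stabilizer is a maximal cyclic subgroup, and distinct axes have no end
in common.

A \emph{right order} is a total order $\prec$ on $F$ that is invariant
under right multiplication.  Given a right order and an axis $z$, let
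$w_z$ be the generator of the stabilizer of $z$ with $w_z\prec1$, and
let $\xi_z$ be the end of $z$ towards which $w_z$ translates.  We have
$w_zu\prec u$ for all $u\in F$, so every ray converging to $\xi_z$ has
a greatest vertex.

\begin{definition}
  Let $Z$ be a finite set of at least two axes, and let $\prec$ be a
  right order.  The \emph{summit} of $Z$ is the greatest vertex $g$ in
  the convex hull of the ends $\xi_z$, $z\in Z$.  Each component $U$
  of $T\smallsetminus\{g\}$ determines the set of those $z\in Z$ for
  which $\xi_z$ is an end of $U$; if this set is non-empty, we call it
  the \emph{class} of $U$.  An axis $z\in Z$ is \emph{extreme} if
  $\{z\}$ is a class for some right order.
\end{definition}

There are always at least two classes, because $g$ lies in the convex
hull.  We will often translate the summit to the identity.  To justify
this, define a new right order by declaring $u\prec^gv$ if
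$gu\prec gv$.  Then $g^{-1}w_zg\prec^g1$, and translation by $g^{-1}$
carries the summit and the classes of $(Z,\prec)$ to those of
$(g^{-1}Z,\prec^g)$.

\subsection{Estimating the characteristic of a rank function}

Because $\Lambda$ is primitive, the components of $\WW\times_\Gamma T$
map to distinct axes in $T$.  Let $\Omega$ be the set of these axes.
For a cell $c$ of $T$, let $\Omega_c$ be the set of axes in $\Omega$
that contain $c$.  It is in bijection with the set of cells of $\WW$
lying over the image of $c$ in $\Gamma$.

\begin{definition}
  A \emph{rank function} is an $F$-invariant real-valued function $h$
  on the finite subsets of $\Omega$ such that $h(\emptyset)=0$ and the
  quantity
  \[
  h(A\mid B)=h(A\cup B)-h(B)
  \]
  is non-negative and does not increase when $B$ is enlarged.  Its
  \emph{characteristic} is
  \[
  \chi(h)=h(\Omega_v)-\sum_e h(\Omega_e),
  \]
  where $v$ is any vertex of $T$ and $e$ runs over representatives of
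  the orbits of edges.
\end{definition}

In other words, $h$ is an invariant polymatroid.  We will use the fact
that
\begin{equation}
  \label{eq:defect}
  h(A_1)+\dots+h(A_m)-h(A_1\cup\dots\cup A_m)
\end{equation}
does not decrease when the sets $A_j$ are enlarged, and so is
non-negative.  Indeed, adding $\ell$ to $A_1$ changes it by
$h(\ell\mid A_1)-h(\ell\mid A_1\cup\dots\cup A_m)$.

\begin{lemma}
  \label{lem:count}
  Every rank function $h$ satisfies $\chi(h)\leq0$.  If
  $Z\subseteq\Omega$ consists of at least two axes through a common
  vertex, and $z\in Z$ is extreme, then
  \[
  h(z)-h(z\mid Z\smallsetminus\{z\})\leq-\chi(h).
  \]
\end{lemma}

\begin{proof}
  In this proof we include every axis in $\Omega$ twice, once with
  each orientation, and evaluate $h$ by forgetting orientations.  This
  does not change $\chi(h)$.  An oriented axis is determined by the
  generator of its stabilizer that translates it forwards, so a
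  bi-invariant order on $F$ induces an $F$-invariant total order on
  $\Omega$.  We use this order only to break ties.

  Let $<$ be any \emph{left}-invariant total order on $F$.  For a cell
  $c$ and $\ell\in\Omega_c$, set
  \[
  \lambda_c(\ell)=\{u\in F\mid u\leq v\text{ for some vertex $v$ of
    $\ell$ at or after }c\}.
  \]
  These sets are totally ordered by inclusion.  If $v$ is either
  endpoint of an edge $e$ of $\ell$, then
  \begin{equation}
    \label{eq:levels}
    \lambda_v(\ell)=\lambda_e(\ell)\cup\{u\mid u\leq v\}.
  \end{equation}
  List $\Omega_c$ in increasing order of $\lambda_c$, breaking ties as
  above, and let $m_c(\ell)=h(\ell\mid P)$, where $P$ is the set of
  predecessors of $\ell$ in the list.  Then
  $h(\Omega_c)=\sum_\ell m_c(\ell)$.  If $\ell$ leaves the vertex $v$
  along the edge $e$, put $\delta(v,\ell)=m_e(\ell)-m_v(\ell)$.  The
  assignment $(v,\ell)\mapsto(e,\ell)$ is an equivariant bijection, so
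  \begin{equation}
    \label{eq:sum}
    -\chi(h)=\sum\delta(v,\ell),
  \end{equation}
  where the sum is over the $F$-orbits of pairs with
  $\ell\in\Omega_v$.

  Call $(v,\ell)$ a \emph{peak} if every vertex of $\ell$ after $v$ is
  less than $v$.  If $(v,\ell)$ is not a peak, then
  $\lambda_e(\ell)=\lambda_v(\ell)$ properly contains
  $\{u\mid u\leq v\}$.  By \eqref{eq:levels}, each predecessor of
  $\ell$ in $\Omega_e$ is then a predecessor in $\Omega_v$, and so
  $\delta(v,\ell)\geq0$.

  To deal with the peaks, fix a vertex $g$.  For each edge $e$ at $g$,
  let $R_e$ be the set of axes that have a peak at $g$ and leave it
  along $e$.  Equivalently,
  $R_e=\{\ell\in\Omega_e\mid g\notin\lambda_e(\ell)\}$.  Thus $R_e$ is
  an initial segment of $\Omega_e$, and $\bigcup_eR_e$ is an initial
  segment of $\Omega_g$.  The total contribution of the peaks to
  \eqref{eq:sum} is therefore
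  \begin{equation}
    \label{eq:peaks}
    \sum_eh(R_e)-h\Big(\bigcup_eR_e\Big)\geq0.
  \end{equation}
  This proves the first assertion.

  For the second, choose a right order $\prec$ for which $\{z\}$ is a
  class, and translate so that the summit $g$ is the identity.  Define
  the left-invariant order by $u<v$ if $v^{-1}u\prec1$.  Then $g$ is
  also the greatest vertex of the convex hull with respect to $<$.
  Orient each axis $\ell\in Z$ towards $\xi_\ell$.  Follow these axes
  forwards from a common vertex until they first diverge, at a vertex
  $v_0$.  The convex hull is the union of their forward rays from
  $v_0$.

  Let $Y\subseteq Z$ consist of the axes whose forward rays from $v_0$
  contain $g$, and let $Y_1,\dots,Y_m$ be the partition of $Y$
  according to the edge along which they leave $g$.  The classes are
  $Y_1,\dots,Y_m$ and, if it is non-empty, $Y_0=Z\smallsetminus Y$.
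  We claim that
  \begin{equation}
    \label{eq:classes}
    -\chi(h)\geq\sum_{j=1}^mh(Y_j)-h(Y\mid Y_0)=\sum_{j=0}^mh(Y_j)-h(Z).
  \end{equation}
  Since one class is $\{z\}$ and $h$ is subadditive, this implies the
  lemma.  If $v_0=g$ then $Y_0$ is empty, and the claim follows from
  \eqref{eq:peaks} and the monotonicity of \eqref{eq:defect}.

  Otherwise, let $v_0,e_0,v_1,\dots,e_{n-1},v_n=g$ be the path from
  $v_0$ to $g$.  For a cell $c\neq g$ of this path, let
  $H_c=\{\ell\in\Omega_c\mid g\notin\lambda_c(\ell)\}$.  Then
  $Y_0\subseteq H_{v_0}$ and $H_{e_{n-1}}=R_{e_{n-1}}$.  By
  \eqref{eq:levels}, $H_e\subseteq H_v$ whenever $v\neq g$ is an
  endpoint of an edge $e$ of the path.

  For $j<n$, let $C_j$ be the set of $\ell\in\Omega_{v_j}$ such that
  $g$ is the greatest element of $\lambda_{v_j}(\ell)$.  These axes
  run from $v_j$ through $e_j$ to $g$, and $Y\subseteq C_j$.  Since
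  $v_j<g$, the same set is obtained with $e_j$ in place of $v_j$.
  Hence $C_j$ comes immediately after $H_{v_j}$ in $\Omega_{v_j}$, and
  immediately after $H_{e_j}$ in $\Omega_{e_j}$.  Using
  $h(C_j\mid H)=h(Y\mid H)+h(C_j\mid Y\cup H)$, we find that
  \begin{align*}
    \sum_{\ell\in C_j}\delta(v_j,\ell)
    &=h(C_j\mid H_{e_j})-h(C_j\mid H_{v_j})\\
    &\geq h(Y\mid H_{e_j})-h(Y\mid H_{v_j}).
  \end{align*}
  None of the pairs $(v_j,\ell)$ with $\ell\in C_j$ is a peak.  They
  lie in distinct orbits, since an element of $F$ carrying one to
  another must fix $g$.  As $h(Y\mid H_{e_j})\geq h(Y\mid H_{v_{j+1}})$
  for $j<n-1$, their total contribution to \eqref{eq:sum} is at least
  \[
  h(Y\mid R_{e_{n-1}})-h(Y\mid Y_0).
  \]
  The sets $Y_1,\dots,Y_m$ lie in distinct sets $R_e$ with
  $e\neq e_{n-1}$, so by \eqref{eq:defect} and \eqref{eq:peaks} the
  peaks contribute at least
  \[
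  \sum_{j=1}^mh(Y_j)-h(Y\mid R_{e_{n-1}}).
  \]
  All remaining terms of \eqref{eq:sum} are non-negative, and adding
  the last two estimates gives \eqref{eq:classes}.
\end{proof}

\subsection{The rank functions of a subgroup}

We now attach two rank functions to $\Gamma'$ and $\ess$.  Let $\BB$
be the set of components of $\Gamma'\times_\Gamma T$.  Each of them
immerses, and hence embeds, in $T$.  For $\ell\in\Omega$, let
$N(\ell)\subseteq\BB$ be the set of components that receive the lines
of $\ess\times_\Gamma T$ lying over $\ell$.  Since $\ess$ is a
subgraph of the fibre product, distinct lines over $\ell$ map to
distinct components.  So $|N(\ell)|=\deg_i\sigma$ when $\ell$ covers
$W_i$.

Let $V_\ell$ be the subspace of the vector space $\QQ[\BB]$ spanned by
the differences of elements of $N(\ell)$.  The formulas
\[
h_1(A)=\Big|\bigcup_{\ell\in A}N(\ell)\Big|\qquad\text{and}\qquad
h_2(A)=\dim\sum_{\ell\in A}V_\ell
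\]
define rank functions.

For a cell $c$ of $T$, let $\BB_c$ be the set of members of $\BB$
whose images contain $c$.  Let $X_c$ be the simple bipartite graph on
$\Omega_c\sqcup\BB_c$ in which $\ell$ is joined to the elements of
$N(\ell)$.  Over the image of $c$ in $\Gamma$, the cells of $\Gamma'$
correspond to the elements of $\BB_c$, the cells of $\ess$ to the
edges of $X_c$, and the cells of $\hat\Gamma$ to the components of
$X_c$.  In particular, $\Lambda'$ is irreducible exactly when, for
every edge $e$, all vertices in $\BB_e$ have valence at least two in
$X_e$.

\begin{lemma}
  \label{lem:characteristics}
  We have $\chi(h_1)=\chi(\Lambda'(\ess))$.  If $\sigma$ is
  surjective, then $\chi(h_2)=\chi(\Gamma')-\chi(\hat\Gamma)$.
\end{lemma}

\begin{proof}
  The number $h_1(\Omega_c)$ counts the cells of $\Lambda'(\ess)$ over
  the image of $c$.  If $\sigma$ is surjective then every component of
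  $X_c$ meets $\BB_c$, and so $h_2(\Omega_c)=|\BB_c|-b_0(X_c)$.  Now
  take alternating sums over the cells of $\Gamma$.
\end{proof}

\section{A deformation argument}

It remains to find extreme axes.  The idea is to start with any right
order and to push the summit towards one of the classes, until that
class has a single member.

Suppose that $F$ acts on $\RR$ on the right by increasing
homeomorphisms, and that the stabilizer of $0$ has been given a right
order.  We obtain a right order on $F$ by declaring that $u\prec v$ if
either $0\cdot u<0\cdot v$, or $0\cdot u=0\cdot v$ and $uv^{-1}$ is
negative in the stabilizer.  We say that this order \emph{refines} the
action.  The stabilizer is free, and its order can be reversed, so we
may prescribe the sign of any one non-trivial element that fixes $0$.

The first lemma says that, along a generic path of actions,
coincidences happen one at a time.

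\begin{lemma}
  \label{lem:generic}
  Let $Q$ be the vertex set of a finite subtree of $T$ containing $1$.
  Consider a family of actions, for $t\in[0,1]$, in which each
  generator $x$ acts by $s\mapsto f_x(t,s)$, where $f_x$ is smooth on
  $\RR^2$ and $\partial f_x/\partial s$ has a positive lower bound on
  $[0,1]\times\RR$.  The family can be perturbed to a continuous
  family of actions such that, for every $t$, the elements of $Q$
  fixing $0$ lie in a cyclic subgroup.  The change in the numbers
  $0\cdot u$, $u\in Q$, can be made arbitrarily small, uniformly in
  $t$.
\end{lemma}

\begin{proof}
  Let $L$ be the vector space of tuples $p=(p_x)$ of real polynomials
  of degree less than $|Q|$, and put
  $f^p_x(t,s)=f_x(t,s)+p_x(s)e^{-s^2}$.  For small $p$ and $t\in[0,1]$
  these maps define an action, and $0\cdot u$ is continuous in
  $(t,p)$.

  Let $\Delta$ be a connected, based, directed graph with at most
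  $|Q|$ vertices, whose edges are labelled by generators so that no
  two edges with the same label have the same initial vertex.
  Consider the triples $(t,p,\eta)$, where $t\in\RR$, $p\in L$ and
  $\eta$ is an injective map from the vertices of $\Delta$ to $\RR$
  sending the base point to $0$.  Let $M_\Delta$ be the set of triples
  such that
  \[
  f_x^p(t,\eta(v))=\eta(v')
  \]
  for each edge from $v$ to $v'$ with label $x$.  By polynomial
  interpolation, these equations have independent derivatives with
  respect to $p$.  So $M_\Delta$ is a manifold of dimension
  $\dim L+\chi(\Delta)$, and if $\chi(\Delta)<0$ then its projection
  to $L$ has measure zero.  There are finitely many such $\Delta$, and
  we choose a small $p$ outside all of these projections.

  Fix $t$.  The map $u\mapsto0\cdot u$ sends the subtree spanned by
  $Q$ onto a subgraph $\Delta$ of the Schreier graph of the orbit of
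  $0$.  By the choice of $p$ we have $\chi(\Delta)\geq0$, so
  $\pi_1\Delta$ is cyclic.  Every element of $Q$ that fixes $0$ labels
  a based loop in $\Delta$.
\end{proof}

The next lemma performs one push.

\begin{lemma}
  \label{lem:push}
  Let $Z$ be a finite set of at least two axes and let $\prec$ be a
  right order, with summit $g$.  Let $U$ be a component of
  $T\smallsetminus\{g\}$ whose class $C$ has at least two elements.
  Then there are a right order $\prec'$, with summit $g'$, and a
  component $U'$ of $T\smallsetminus\{g'\}$, with class
  $C'\neq\emptyset$, such that $U'\subseteq U$ and $C'\subseteq C$,
  and at least one of these inclusions is strict.
\end{lemma}

\begin{proof}
  Translate so that $g=1$.  After inverting a generator if necessary,
  we may assume that $U$ contains the generator $a$.  Throughout,
  $w_z$ and $\xi_z$ refer to $\prec$, and $\xi'_z$ is the end
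  determined by $\prec'$.

  Write $w_z=q_zc_zq_z^{-1}$ as a reduced word with $c_z$ cyclically
  reduced, and let $P_z$ be the set of non-empty prefixes of $q_zc_z$.
  Every vertex other than $1$ on the ray from $1$ to $\xi_z$ has the
  form $w_z^ju$ with $j\geq0$ and $u\in P_z$.  Let
  $Q=\{1\}\cup\bigcup_zP_z$.  Since $1$ is the summit, it is the
  greatest element of $Q$.

  Choose an order-preserving map $\eta:Q\to\RR$ with $\eta(1)=0$ and
  $\eta(u)<-1$ for $u\neq1$.  For each generator $x$, the partial map
  $\eta(u)\mapsto\eta(ux)$, defined when $u,ux\in Q$, is increasing.
  Extend it to a smooth map $f_x:\RR\to\RR$ whose derivative has a
  positive lower bound.  The resulting action has $0\cdot u=\eta(u)$
  for $u\in Q$.  As $q_zc_z=w_zq_z\prec q_z$, every $z\in Z$ satisfies
  \begin{equation}
    \label{eq:low}
    0\cdot q_zc_z<0\cdot q_z\qquad\text{and}\qquad
    0\cdot u<0\ \text{ for all }u\in P_z.
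  \end{equation}
  The first inequality is equivalent to $0\cdot w_z<0$.

  Now let $\beta$ be a smooth non-decreasing function that vanishes on
  $(-\infty,-1]$ and has $f_a(0)+\beta(0)>0$.  For $t\in[0,1]$,
  replace $f_a$ by $f_a+t\beta$ and leave the other generators alone.
  If $z\notin C$, then the path from $1$ to $q_zc_z$ does not contain
  the edge from $1$ to $a$.  Any edge from $u$ to $ua$ that it does
  contain, in either direction, has $\eta(u)<-1$.  So the numbers
  $0\cdot u$, $u\in P_z$, do not depend on $t$.  We therefore have the
  first three of the following properties.  They survive a small
  perturbation, and Lemma~\ref{lem:generic} provides the fourth.
  \begin{enumerate}
  \item[(i)] If $z\notin C$, then \eqref{eq:low} holds for all $t$.
  \item[(ii)] If $z\in C$, then $0\cdot w_z<0$ at $t=0$.
  \item[(iii)] At $t=1$ we have $0\cdot a>0$.
  \item[(iv)] For each $t$, the elements of $Q$ fixing $0$ lie in a
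    cyclic subgroup.
  \end{enumerate}

  The order $\prec'$ will refine one of these actions.  By (i), every
  $z\notin C$ then has $\xi'_z=\xi_z$, and $1$ is the greatest vertex
  on the ray from $1$ to $\xi'_z$.  An axis in $C$ that misses $1$
  lies entirely in $U$, so $\xi'_z$ is an end of $U$ whatever the
  order.  Let $C_1$ be the set of axes in $C$ that pass through $1$.
  For these, $w_z=c_z\in Q$.  There are three cases.

  Suppose first that no $w_z$ with $z\in C_1$ ever fixes $0$.  Let
  $\prec'$ refine the action at $t=1$.  By (ii) and continuity,
  $\xi'_z=\xi_z$ for all $z\in C_1$, so $\xi'_z$ is an end of $U$
  exactly when $z\in C$.  The new convex hull contains $1$ and $a$,
  and $1\prec'a$ by (iii).  Hence $g'\in U$.

  Otherwise, consider the action at the first time when some $w=w_y$
  with $y\in C_1$ fixes $0$.  Since $\langle w\rangle$ is a maximal
  cyclic subgroup, (iv) shows that all elements of $Q$ fixing $0$ are
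  powers of $w$.  It follows that $0\cdot w_z<0$ for all
  $z\in C_1\smallsetminus\{y\}$, and that no proper non-empty prefix
  of $w$ fixes $0$.

  In the second case, some prefix $u$ of $w$ has $0\cdot u>0$.  Choose
  the refinement with $w\prec'1$.  Again $\xi'_z$ is an end of $U$
  exactly when $z\in C$.  The new convex hull contains $u$, and
  $1\prec'u$, so $g'\in U$.

  In the third case, $0\cdot u<0$ for every proper non-empty prefix
  $u$ of $w$.  Choose the refinement with $1\prec'w$.  Now $\xi'_y$ is
  the other end of $y$, so $\xi'_z$ is an end of $U$ exactly when $z$
  belongs to the non-empty set $C\smallsetminus\{y\}$.  The vertices
  after $1$ on the ray from $1$ to $\xi'_y$ are the elements
  $w^{-j}u$, where $j\geq1$ and $u$ is a proper prefix of $w$,
  possibly empty.  They satisfy $w^{-j}u\prec'u\preceq'1$.  Since $1$
  lies in the new convex hull, either $g'=1$ or $g'\in U$.  If $g'=1$,
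  we take $U'=U$ and $C'=C\smallsetminus\{y\}$.

  It remains to choose $U'$ when $g'\in U$.  Of the two or more
  components of $T\smallsetminus\{g'\}$ that have a class, take one
  that does not contain $1$.  It is properly contained in $U$, and its
  class is contained in $C$.
\end{proof}

\begin{lemma}
  \label{lem:extreme}
  Every finite set $Z$ of at least two axes has at least two extreme
  members.
\end{lemma}

\begin{proof}
  Start with any right order, with summit $g_0$.  There are at least
  two classes, so it is enough to find an extreme axis in a given
  class $C$.  Apply Lemma~\ref{lem:push} repeatedly, for as long as
  the current class has at least two elements.

  The class can shrink only finitely often.  Each time the component
  shrinks, the summit moves further from $g_0$.  But while the class
  has two elements, the summit lies on the rays from $g_0$ to two
  distinct ends of axes in $Z$, and only finitely many vertices have
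  this property.  So the process stops, at a class $\{z\}\subseteq C$.
\end{proof}

We can now combine Lemmas~\ref{lem:count}, \ref{lem:characteristics}
and \ref{lem:extreme}.

\begin{proof}[Proof of Theorem \ref{maintheorem}]
  Fix an edge $e$ of $T$ with $|\Omega_e|\geq2$.  If there is no such
  edge, then $\Lambda'$ is never irreducible and there is nothing to
  prove.

  For the first assertion, let $z$ be an extreme member of
  $Z=\Omega_e$, and let $W_i$ be the circle that it covers.  These
  choices depend only on $\Lambda$.  If $\Lambda'$ is irreducible,
  then it is surjective, and each element of $N(z)$ also belongs to
  $N(\ell)$ for some other $\ell\in Z$.  Thus
  $h_1(z\mid Z\smallsetminus\{z\})=0$, and
  \[
  \deg_i\sigma=h_1(z)\leq-\chi(h_1)=-\chi(\Gamma').
  \]

  For the second assertion, let $d=\min_i\deg_i\sigma$.  By
  Lemma~\ref{lem:characteristics}, the first inequality says that
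  $d-1\leq-\chi(h_2)$.  If $d=1$, this is the first part of
  Lemma~\ref{lem:count}.  If $d\geq2$, then every vertex of $X_e$ has
  valence at least two.  An end block $X$ of $X_e$ is therefore a
  $2$-connected subgraph containing at most one cut vertex of $X_e$.
  The set $Z$ of axes in $X$ has at least two elements, and by
  Lemma~\ref{lem:extreme} it has an extreme member $z$ that is not a
  cut vertex.  All the neighbours of $z$ lie in $X$, and any two of
  them are joined by a path in $X\smallsetminus\{z\}$.  So $V_z$ is
  contained in the sum of the $V_\ell$ with
  $\ell\in Z\smallsetminus\{z\}$, and Lemma~\ref{lem:count} gives
  \[
  d-1\leq\dim V_z=h_2(z)\leq-\chi(h_2).
  \]

  Finally, we check that $\chi(\hat\Gamma)\leq-1$.  The map
  $\WW\to\hat\Gamma$ is a surjective immersion, so $\hat\Gamma$ is a
  core graph.  By irreducibility, $\WW$ passes at least twice over
  each of its edges.  Since $\Lambda$ is primitive and factors through
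  $\hat\Gamma$, no component of $\hat\Gamma$ can be a circle.
\end{proof}

\end{document}
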